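\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Dbar}{\overline{D}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Residues and attracting cycles]{Residues, $p$-adic attracting cycles, and the height of post-critically finite maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Benedetto, Ingram, Jones, and Levy says that the post-critically finite rational functions of a given degree, other than the flexible Latt\`es maps, have bounded height in moduli space. It rests on their result that a sufficiently attracting non-archimedean fixed point, if not superattracting, attracts an infinite critical orbit. We give a short algebraic proof of that result, with the same constant, by adding up the residues of one rational function. The proof uses no Berkovich spaces, affinoids, or Newton polygons.
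\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\phi$ be a rational function of degree $d\geq 2$, and write $\phi^n$ for its $n$th iterate. One calls $\phi$ \emph{post-critically finite} (PCF) when the forward orbit of each critical point is a finite set. In the moduli space $\mathcal{M}_d$ of conjugacy classes of maps of degree $d$, Thurston's rigidity theorem shows that the complex PCF points are algebraic, with the exception of the curves of flexible Latt\`es maps. Silverman conjectured that these algebraic points have bounded height \cite[Conjecture~6.30]{barbados}, and Benedetto, Ingram, Jones, and Levy proved this in the following form. As in their paper, the height on $\mathcal{M}_d$ is the one defined by the multiplier spectrum, which we recall in Section~\ref{global}.

\begin{theorem}[{\cite[Theorem~1.1]{bijl}}]\label{th:pcf}
Let $d\geq 2$. The set of PCF points of $\mathcal{M}_d(\Qbar)$ is the union of the flexible Latt\`es locus and a set of bounded height. Consequently, for each $B\geq 1$, the PCF maps of degree $d$ which are definable over a number field of degree at most $B$, and are not flexible Latt\`es maps, fall into finitely many conjugacy classes over $\Qbar$.
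\end{theorem}

The purpose of this article is to give a simpler proof. The substance of the theorem is a local statement, for which we need some terminology. If $\gamma$ is a periodic point of $\phi$ of minimal period $n$, its \emph{multiplier} is $\lambda=(\phi^n)'(\gamma)$, computed in any coordinate in which $\gamma\neq\infty$. Over a field with an absolute value, a point $x$ is \emph{strictly attracted} to the cycle of $\gamma$ if $\phi^{nk}(x)$ converges to a point of the cycle as $k\to\infty$, while no iterate of $x$ lies on the cycle. Such a point has infinite orbit.

\begin{theorem}[{\cite[Theorem~1.2]{bijl}}]\label{th:local}
Let $d\geq 2$, and let $K$ be an algebraically closed field, of characteristic $0$ or greater than $d$, with a non-trivial non-archimedean absolute value $|\cdot|$. Put
\[\epsilon=\min\{|m|^d:1\leq m\leq d\}.\]
If $\phi\in K(z)$ has degree $d$, then every fixed point of $\phi$ whose multiplier satisfies $0<|\lambda|<\epsilon$ strictly attracts a critical point of $\phi$.
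\end{theorem}

For a PCF map over a number field, Theorem~\ref{th:local} bounds each nonzero multiplier from below at the finite places, and a theorem of Fatou does so at the infinite places. The outcome is the following estimate, from which Theorem~\ref{th:pcf} follows quickly.

\begin{cor}[{\cite[Corollary~1.3 and Section~2]{bijl}}]\label{cor:height}
If $\lambda$ is the multiplier of a fixed point of a PCF map $\phi\in\Qbar(z)$ of degree $d\geq 2$, then its logarithmic Weil height satisfies
\[h(\lambda)\leq d\log\lcm(1,\ldots,d).\]
In particular, $h(\lambda)\leq\log 4$ when $d=2$.
\end{cor}

The proof of Theorem~\ref{th:local} in \cite{bijl} takes place on the Berkovich line. It follows a piecewise linear function, built from the Newton copolygons of $\phi$ and $\phi'$, along paths to the boundary points of the preimage of a disk. The points at which the slopes change sign cut out an affinoid, in which one then counts zeros and critical points. The later treatments known to us depend on the same construction. Ingram \cite{ingram} strengthened Theorem~\ref{th:pcf} by comparing the critical height with an ample height on $\mathcal{M}_d$, taking \cite[Theorem~4.1]{bijl} as an input. Rivera-Letelier \cite{rl} recently found the sharp condition for a cycle to attract a critical point, not necessarily strictly, and improved the condition for strict attraction to cycles of period greater than one. For fixed points his condition for strict attraction is that of Theorem~\ref{th:local}, and he uses variants of the function of \cite{bijl} to construct the affinoid on which his computations are made.

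Our proof replaces that construction by an identity. We choose a coordinate in which the fixed point is $\infty$, all finite zeros and poles of $\phi$ lie in the closed unit disk, and $0$ and $1$ are among them. Then the finite poles of
\[g(z)=\frac{\phi(z)}{z(z-1)\phi'(z)}\]
are critical points of $\phi$, and their residues add up to $1$. If none of these critical points escaped from the unit disk, the pigeonhole principle would place each one in a small disk containing more zeros than poles of $\phi$. Cauchy's estimate shows that such a disk contributes less than $1$ in absolute value to the sum of the residues, and this contradicts the ultrametric inequality.

The same argument gives the other two theorems in the introduction of \cite{bijl}. Neither is needed for Theorem~\ref{th:pcf}. In the first we leave out the trivial case in which $a$ is itself critical.

\begin{theorem}[{\cite[Theorem~1.4]{bijl}}]\label{th:nondyn}
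Let $K$, $d$, $\epsilon$, and $\phi$ be as in Theorem~\ref{th:local}, with $\phi(\infty)=\infty$. Let $a\in K$ be neither a pole nor a critical point of $\phi$, and let $r$ be the distance from $a$ to the nearest other point of $K$ at which $\phi$ equals $\phi(a)$ or $\infty$. Then some critical point $\beta$ of $\phi$ satisfies
\[0<|\phi(\beta)-\phi(a)|\leq\epsilon^{-1}r|\phi'(a)|.\]
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.5]{bijl}}]\label{th:cycles}
Let $K$, $d$, and $\phi$ be as in Theorem~\ref{th:local}, and assume that the residue characteristic of $K$ is $0$ or greater than $d$. Then every cycle of $\phi$ whose multiplier satisfies $0<|\lambda|<1$ strictly attracts a critical point of $\phi$.
\end{theorem}

Several of our ingredients come from elsewhere. The passage from Theorem~\ref{th:local} to Theorem~\ref{th:pcf} is that of \cite{bijl}. So is the choice of coordinate, apart from an inversion $z\mapsto 1/z$, which is also used in \cite{rl}. The non-archimedean Cauchy estimate is classical (see \cite[Chapter~2]{fvp} for residues in this setting), and for logarithmic derivatives it amounts to the lower bound in \cite[Lemma~3.3]{bijl}. The pigeonhole step is in the spirit of the Boutroux--Cartan lemma on the set where a polynomial is small. Finally, $g\,dz$ is the contraction of the vector field $\phi^*(z\,\partial/\partial z)$ with the quadratic differential $dz^2/(z(z-1))$, which has a double pole at the fixed point. Over $\CC$, Epstein \cite{epstein} used quadratic differentials with such poles to produce infinite critical orbits. What is new here is the proof of Theorem~\ref{th:value} below.

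The article is organized as follows. Section~\ref{global} recalls the global background and derives Corollary~\ref{cor:height} and Theorem~\ref{th:pcf} from Theorem~\ref{th:local}. Section~\ref{residues} proves Cauchy's estimate. Theorems~\ref{th:local} and~\ref{th:nondyn} are proved in Section~\ref{proof}, and Theorem~\ref{th:cycles} in Section~\ref{cycles}.

\section{Background on heights and multiplier spectra}\label{global}

Our reference for this section is \cite[Chapters~3, 4, and~6]{ads}. The moduli space $\mathcal{M}_d$ is a variety over $\QQ$ whose points over $\Qbar$, or over $\CC$, are the conjugacy classes of rational functions of degree $d$ over that field.

\begin{defn}
A rational function $\phi$ is a \emph{flexible Latt\`es map} if $\phi(\pi(P))=\pi([m]P+T)$ for all points $P$ of some elliptic curve $E$. Here $\pi:E\to\PP^1$ is a quotient map for the action of $\pm1$, $m\geq 2$ is an integer, and $T$ is a $2$-torsion point.
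\end{defn}

These maps are PCF \cite[Proposition~6.45]{ads}.

For $n\geq 1$, the elementary symmetric functions of the multipliers of $\phi^n$ at its $d^n+1$ fixed points give a morphism $\Lambda_n:\mathcal{M}_d\to\AA^{d^n+1}$ defined over $\QQ$ \cite[Section~4.5]{ads}. We quote two theorems of complex dynamics, both of which are also quoted in \cite{bijl}.

\begin{theorem}[{\textbf{McMullen} \cite[Corollary~2.3]{mcmullen}}]\label{th:mcmullen}
If $N$ is large enough in terms of $d$, then each fiber of
\[\Lambda=(\Lambda_1,\ldots,\Lambda_N):\mathcal{M}_d(\CC)\to\AA^M(\CC)\]
contains only finitely many points outside the flexible Latt\`es locus.
\end{theorem}

\begin{theorem}[{\textbf{Fatou}; see \cite[Section~8 and Corollary~14.5]{milnor}}]\label{th:fatou}
A PCF map in $\CC(z)$ of degree at least $2$ has no fixed point whose multiplier satisfies $0<|\lambda|<1$.
\end{theorem}

\begin{defn}
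Let $L$ be a number field. The \emph{Weil height} of $x=(x_1,\ldots,x_M)\in\AA^M(L)\subseteq\PP^M(L)$ is
\[h(x)=\sum_{v}\frac{[L_v:\QQ_v]}{[L:\QQ]}\log\max\{1,|x_1|_v,\ldots,|x_M|_v\},\]
where $v$ runs over the places of $L$, and $|\cdot|_v$ extends a standard absolute value of $\QQ$. The height in Theorem~\ref{th:pcf} is $h\circ\Lambda$, for any fixed $N$ as in Theorem~\ref{th:mcmullen}.
\end{defn}

The weights of the places above a given place of $\QQ$ add up to $1$, and the product formula gives $h(\lambda)=h(1/\lambda)$ for $\lambda\in L^\times$. By Northcott's theorem, $\AA^M(\Qbar)$ has only finitely many points of bounded height and bounded degree.

\begin{proof}[Proof of Corollary~\ref{cor:height} and Theorem~\ref{th:pcf}]
Write $\ell(d)=\lcm(1,\ldots,d)$. Let $\phi\in\Qbar(z)$ be PCF of degree $d$, and let $\lambda$ be the multiplier of a fixed point. As $h(0)=0$, we may suppose that $\lambda\neq 0$. Choose a number field $L$ over which $\phi$ and the fixed point are defined. For each place $v$ of $L$, the map $\phi$ is still PCF over an algebraic closure of $L_v$, so none of its critical points is strictly attracted to the fixed point. Theorems~\ref{th:fatou} and~\ref{th:local} therefore give
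\[|\lambda|_v\geq 1\quad\text{if }v\mid\infty,
\qquad
|\lambda|_v\geq\min_{1\leq m\leq d}|m|_p^d=|\ell(d)|_p^d\quad\text{if }v\mid p.\]
Hence
\[h(\lambda)=h(1/\lambda)\leq\sum_p\log|\ell(d)|_p^{-d}=d\log\ell(d),\]
which is Corollary~\ref{cor:height}.

Each iterate $\phi^n$ is PCF of degree $d^n$, so the corollary applies to it. An elementary symmetric function of $\lambda_1,\ldots,\lambda_k$ has absolute value at most $\prod_i\max\{1,|\lambda_i|_v\}$ at a finite place, and at most $2^k$ times this product at an infinite place. Thus
\[h(\Lambda(\phi))\leq\sum_{n=1}^N(d^n+1)\bigl(d^n\log\ell(d^n)+\log 2\bigr),\]
and this proves the first assertion of Theorem~\ref{th:pcf}. If $\phi$ is defined over a number field of degree at most $B$, then so is $\Lambda(\phi)$. Northcott's theorem leaves finitely many possibilities for $\Lambda(\phi)$, and by Theorem~\ref{th:mcmullen} each comes from finitely many classes outside the flexible Latt\`es locus.
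\end{proof}

\section{Background on residues}\label{residues}

From now on, $K$ is an algebraically closed field with a non-trivial non-archimedean absolute value, and $\OO=\{x\in K:|x|\leq 1\}$. The absolute value of an integer is always taken in $K$. We assume nothing about the characteristic in this section or in Theorem~\ref{th:value}.

A \emph{disk} is a set $D=\Dbar(c,r)=\{x\in K:|x-c|\leq r\}$ with $r\in|K^\times|$. Any two disks are nested or disjoint. The Gauss norm of $D$ is defined on polynomials by
\[\Bigl\|\sum_i u_i(z-c)^i\Bigr\|_D=\max_i|u_i|r^i.\]
It is multiplicative by Gauss's lemma, so it extends multiplicatively to $K(z)$, with values in $|K|$. It is determined by the values $\|z-a\|_D=\max\{r,|c-a|\}$, which do not depend on the choice of center $c$.

For $g\in K(z)$ and $X\subseteq K$, let $\Res_X(g)$ denote the sum of the residues of $g\,dz$ at the points of $X$. The partial fraction decomposition of $g$ shows that
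\begin{equation}\label{eq:total}
\Res_K(g)=\text{the coefficient of $z^{-1}$ in the expansion of $g$ in $K((z^{-1}))$.}
\end{equation}

\begin{lemma}[Cauchy's estimate]\label{lem:cauchy}
If $g\in K(z)$ and $D$ is a disk of radius $r$, then
\[|\Res_D(g)|\leq r\|g\|_D.\]
\end{lemma}

\begin{proof}
Write $D=c+t\OO$. Replacing $g(z)$ by $t\,g(c+tz)$ reduces us to the case $D=\OO$ and $r=1$. We may assume that $g\neq0$ and, after scaling, that $\|g\|_\OO=1$.

Write $g=A/(BC)$ with $A\in K[z]$, where $B=\prod(z-b)$ is taken over the poles $b\in\OO$ of $g$, and $C=\prod(1-z/b')$ over the poles $b'\in K\setminus\OO$, with multiplicity. Then $A$, $B$, and $C$ have norm $1$, so they lie in $\OO[z]$. Each ideal $(z-b,\,1-z/b')$ of $\OO[z]$ contains the unit $1-b/b'$. Hence $UB+VC=1$ for some $U,V\in\OO[z]$, and
\[g=\frac{AV}{B}+\frac{AU}{C}.\]
The first term has all of its finite poles in $\OO$, and the second has none there. So $\Res_\OO(g)=\Res_K(AV/B)$. Because $B$ is monic, the expansion of $AV/B$ in powers of $z^{-1}$ has coefficients in $\OO$, and \eqref{eq:total} gives $|\Res_\OO(g)|\leq 1$.
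\end{proof}

For nonzero $f\in K(z)$, let $n_f(D)$ be the number of zeros of $f$ in $D$ minus the number of poles in $D$, both with multiplicity. The function $f'/f$ has at most simple poles, and its residue at any point is the order of $f$ there. Applied to $f'/f$, Lemma~\ref{lem:cauchy} therefore reads
\begin{equation}\label{eq:log}
|n_f(D)|\leq r\|f'/f\|_D.
\end{equation}

\section{Proof of Theorems~\ref{th:local} and~\ref{th:nondyn}}\label{proof}

Both theorems reduce, by a change of coordinates, to the following statement about critical values.

\begin{theorem}\label{th:value}
Let
\[f(z)=\frac{(z-a_1)\cdots(z-a_d)}{(z-b_1)\cdots(z-b_{d-1})}\]
be in lowest terms, and suppose that
\[\{0,1\}\subseteq\{a_1,\ldots,a_d,b_1,\ldots,b_{d-1}\}\subseteq\OO.\]
Let $0<\mu\leq 1$, and suppose that
\begin{equation}\label{eq:mu}
|n_f(D)|\geq\mu\quad\text{for every disk $D$ such that the integer $n_f(D)$ is nonzero.}
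\end{equation}
Then $f$ has a critical point $c\in K$ with $\mu^d\leq|f(c)|<\infty$.
\end{theorem}

\begin{proof}
At infinity we have $f'/f=z^{-1}+O(z^{-2})$. In particular $f'\neq 0$, and the function
\[g(z)=\frac{f(z)}{z(z-1)f'(z)}\]
also has an expansion $z^{-1}+O(z^{-2})$. By \eqref{eq:total},
\begin{equation}\label{eq:one}
\Res_K(g)=1.
\end{equation}
Applying \eqref{eq:mu} to small disks, we see that the order of $f$ at each $a_i$ and each $b_j$ is nonzero in $K$. So $f'/f$ has a simple pole at each of these points. They include $0$ and $1$, and it follows that every pole $c\in K$ of $g$ satisfies $f(c)\neq 0,\infty$ and $f'(c)=0$. Suppose, for a contradiction, that $|f(c)|<\mu^d$ for all of these poles.

Fix one such pole $c$. It lies in $\OO$, since $|f(z)|=|z|$ for $|z|>1$. Put $x_i=|c-a_i|$ and $y_j=|c-b_j|$, put $y_d=1$, and number the zeros and poles so that
\[0<x_1\leq\cdots\leq x_d,\qquad 0<y_1\leq\cdots\leq y_d=1.\]
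Since $\prod_{i=1}^d(x_i/y_i)=|f(c)|<\mu^d$, there is an index $i$ with $x_i<\mu y_i$. Let $r=x_i$ and $D_c=\Dbar(c,r)$. Then $r<\mu$. Moreover $D_c$ contains $a_1,\ldots,a_i$ but no $b_j$ with $j\geq i$, so $n_f(D_c)\geq 1$.

By \eqref{eq:log} and \eqref{eq:mu} we have $\|f'/f\|_{D_c}\geq\mu/r$. We also have $\|z(z-1)\|_{D_c}\geq r$, because each factor has norm at least $r$, and at least one of $|c|$ and $|c-1|$ equals $1$. Lemma~\ref{lem:cauchy} now gives
\[|\Res_{D_c}(g)|\leq r\|g\|_{D_c}=\frac{r}{\|z(z-1)\|_{D_c}\,\|f'/f\|_{D_c}}\leq\frac{r}{\mu}<1.\]

The maximal members of the finite set of disks $D_c$ are pairwise disjoint, and they cover the poles of $g$ in $K$. Summing over them, we get $|\Res_K(g)|<1$, contrary to \eqref{eq:one}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Move the fixed point to $\infty$. As $\lambda\neq 0$, we then have $\phi=\lambda^{-1}P/Q$, where $P$ and $Q$ are coprime monic polynomials of degrees $d$ and $d-1$. Affine conjugation preserves this form. As $\lambda\neq1$, the polynomial $P-\lambda zQ$ has degree $d$, and its roots are fixed points of $\phi$. After a translation we may therefore assume that $P(0)=0$. The polynomial $Q$ has a root, necessarily nonzero, so after a dilation we may also assume that $1$ is a root of $PQ$ of largest absolute value.

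Let $f=\lambda\phi=P/Q$ and $\mu=\min\{|m|:1\leq m\leq d\}$. The hypothesis on the characteristic gives $\mu>0$, and \eqref{eq:mu} holds because $-d\leq n_f(D)\leq d$. By Theorem~\ref{th:value} there is a critical point $c$ of $\phi$ with
\[1<\mu^d/|\lambda|\leq|\phi(c)|<\infty.\]
For $|z|>1$ we have $|\phi(z)|=|z|/|\lambda|$. Hence the orbit of $c$ tends to $\infty$ and never reaches it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nondyn}]
The fiber of $\phi$ over $\phi(a)$ lies in $K$, and it contains a point other than $a$ because $a$ is not critical. So $r$ is finite. Choose $t$ with $|t|=r$ and $\phi(a+t)\in\{\phi(a),\infty\}$, and let
\[f(z)=\frac{t\,\phi'(a)}{\phi(a+t/z)-\phi(a)}.\]
This function has degree $d$, and $f(z)=z+O(1)$ at infinity. Its finite zeros and poles include $0$ and $1$, and they lie in $\OO$ by the definition of $r$. Theorem~\ref{th:value}, with the same $\mu$ as above, yields a critical point $c$ of $f$ with $\epsilon\leq|f(c)|<\infty$. Since $f(0)=0$, we have $c\neq 0$, and we may take $\beta=a+t/c$.
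\end{proof}

\begin{example}
For $f(z)=z^d/(z-1)^{d-1}$ one finds that $g(z)=1/(z-d)$ and $f(d)=d^d/(d-1)^{d-1}$. If $K=\CC_p$ and $d$ is a power of $p$, then we may take $\mu=|d|$, and the only critical value other than $0$ and $\infty$ has absolute value exactly $\mu^d$. So equality can hold in Theorem~\ref{th:value}. Up to inversion and a constant factor, $f$ is one of the extremal polynomials of \cite[Section~5]{bijl}.
\end{example}

\section{Cycles of arbitrary period}\label{cycles}

To prove Theorem~\ref{th:cycles}, we must check that \eqref{eq:mu} holds with $\mu=1$ for an iterate of $\phi$. In \cite{bijl}, the corresponding step uses the multiplicities of tangent directions in the Berkovich line. The next lemma is an elementary substitute.

\begin{lemma}\label{lem:comp}
Suppose that $|m|=1$ for $1\leq m\leq d$, and let $f$ be a composition of nonconstant rational functions of degree at most $d$. Then \eqref{eq:mu} holds with $\mu=1$.
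\end{lemma}

\begin{proof}
After an affine substitution we may take $D=\OO$. For a nonconstant rational function $F=P/Q$ in lowest terms and $w\in\PP^1(K)$, let $N_F(w)$ be the number of solutions of $F=w$ in $\OO$, with multiplicity. Scale $P-wQ$, or $Q$ if $w=\infty$, to have norm $1$. Then $N_F(w)$ is the degree of its reduction modulo the maximal ideal of $\OO$, as one sees by factoring. Any three of these scaled polynomials satisfy a linear relation whose largest coefficient has absolute value $1$. Their reductions are therefore nonzero and linearly dependent, and cannot have three different degrees.

Thus $N_F$ takes at most two values. Put $k(F)=\max N_F-\min N_F$. For nonconstant $\psi$, the number
\[N_{\psi\circ F}(w)=\sum_{\psi(u)=w}N_F(u)\]
is a sum of $\deg\psi$ terms, the points $u$ being repeated according to multiplicity. It follows that $k(\psi\circ F)=j\,k(F)$ for an integer $j$ with $0\leq j\leq\deg\psi$. The identity map has $k=1$, so by induction $k(f)$ is a product of integers between $0$ and $d$. Finally, $n_f(\OO)=N_f(0)-N_f(\infty)$ is either $0$ or $\pm k(f)$.
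\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cycles}]
Let $n$ be the period of the cycle, and choose a point on it. This is a fixed point of $\phi^n$ with multiplier $\lambda$. Normalize $\phi^n$ as in the first paragraph of the proof of Theorem~\ref{th:local}, which makes no use of the characteristic. By Lemma~\ref{lem:comp}, Theorem~\ref{th:value} applies to $f=\lambda\phi^n$, of degree $d^n$, with $\mu=1$. We obtain a critical point $c$ of $\phi^n$ with $1<|\phi^n(c)|<\infty$. As before, its orbit under $\phi^n$ tends to $\infty$ without reaching it. By the chain rule, one of $c,\phi(c),\ldots,\phi^{n-1}(c)$ is a critical point of $\phi$, and that point is strictly attracted to the cycle.
\end{proof}

\end{document}
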